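\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\mathcal G}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\rmd}{{\rm d}}

\title[Circulation around a smooth Navier-slip obstacle]{The circulation selected by viscosity in steady flow\\ past a smooth Navier-slip obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider steady planar Navier--Stokes flow past a smooth Navier-slip obstacle with no symmetry. If the obstacle is convex, or the slip length is small enough, we construct solutions attaining the prescribed velocity at infinity for all large Reynolds numbers. They converge to a potential flow whose circulation is the unique root of an explicit boundary integral. This law replaces the Kutta condition for such bodies.
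\end{abstract}

\maketitle

\section{Introduction}

A rigid cylinder held in a uniform stream is the basic model of aerodynamics. If the flow is inviscid and irrotational, it is known up to one number, the circulation, which by the Kutta--Joukowski theorem gives the lift. It is customary to fix this number by the Kutta condition when the body has a sharp trailing edge, and by symmetry when the body is symmetric about the stream. For a smooth body of general shape neither rule applies. Howarth \cite{Ho} used, within an approximate boundary layer theory, the requirement that no net vorticity enter the wake. Gonzalez and Taha \cite{GT} proposed an inviscid variational principle. The mathematical problem is to decide which circulation, if any, steady Navier--Stokes flows select as the viscosity vanishes.

The first difficulty is existence. For no-slip walls, Leray \cite{Le} constructed solutions with finite Dirichlet integral but could not verify the condition at infinity. Such solutions have a limit \cite{GW,Am,KPR}, and the prescribed limit is attained at small Reynolds number \cite{FS,KR}. The case of large Reynolds number is one of Yudovich's problems \cite{Yu}; see \cite{EC} for its present status. For slip walls, Konieczny \cite{Ko} obtained solutions for large data, again without control of the limit at infinity, and computations can be found in \cite{GS}. Selection by vanishing viscosity has mainly been studied for closed streamlines and in channels \cite{Ba,Wo,DIN,GXX,CWW}. Flow past a body has two further features, stagnation points on the wall and an infinite wake. In this paper we solve both the existence problem and the selection problem for Navier-slip walls at large Reynolds number.

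Let $\Omega\subset\R^2$ be the exterior of a smooth Jordan curve. Denote by $n$ the unit normal pointing into the fluid, by $\tau$ the clockwise unit tangent, and by $\kappa$ the curvature, which is nonnegative for a convex obstacle. The equations are
\begin{alignat}{2}
u\cdot\na u+\na p&=\nu\Delta u,\qquad \na\cdot u=0 &\qquad&\text{in }\Omega,\label{e1}\\
2(\DD u\,n)\cdot\tau&=\alpha\,u\cdot\tau,\qquad u\cdot n=0 &&\text{on }\p\Omega,\label{e2}\\
u&\to e_1 &&\text{as }|x|\to\infty.\label{e3}
\end{alignat}
Here $\DD u$ is the symmetric gradient and the smooth function $\alpha\ge0$ is the inverse slip length. We assume
\begin{equation}\label{sign}
2\kappa+\alpha\ge0\quad\text{on }\p\Omega .
\end{equation}
This holds for every convex obstacle, even with free slip, and for every obstacle once the slip length is small enough. The drag and lift are $(\mathsf D,\mathsf L)=\int_{\p\Omega}(2\nu\DD u\,n-pn)\,\rmd s$.

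We choose the unit of length so that there is a conformal map $\Phi:\{|z|>1\}\to\Omega$ with $\Phi'(\infty)=1$. Let $U_g$ be the potential flow which is tangent to $\p\Omega$, tends to $e_1$, and has clockwise circulation $4\pi g$. For $|g|<1$ it has a front and a rear stagnation point on $\p\Omega$. Let $t_g(x)$ be the integral of $|U_g|\,\rmd s$ along the wall, following the flow from $x$ to the rear stagnation point, and set
\begin{equation}\label{Idef}
\I(g):=\int_{\p\Omega}(2\kappa+\alpha)\,\frac{(U_g\cdot\tau)\,|U_g|}{\sqrt{t_g}}\,\rmd s .
\end{equation}

\begin{thm}\label{main}
Assume \eqref{sign}. Then $\I$ has exactly one zero $g_*\in(-1,1)$, and the following hold.
\begin{itemize}
\item There is $\nu_0>0$ such that for every $\nu\in(0,\nu_0)$ the problem \eqref{e1}--\eqref{e3} has a smooth solution $u^\nu$ with
\begin{equation}\label{rates}
\|u^\nu-U_{g_\nu}\|_{L^\infty(\Omega)}\lesssim\nu^{\frac14},\qquad
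\|\na(u^\nu-U_{g_\nu})\|_{L^2(\Omega)}\lesssim\nu^{\frac14}|\log\nu|^{\frac12},
\end{equation}
where $g_\nu\to g_*$ as $\nu\to0$. Its lift and drag satisfy
\begin{equation}\label{forces}
\mathsf L\to4\pi g_*,\qquad \nu^{-1}\mathsf D\to\int_{\p\Omega}(2\kappa+\alpha)|U_{g_*}|^2\,\rmd s .
\end{equation}
\item If any sequence of smooth solutions of \eqref{e1}--\eqref{e3} with $\nu\to0$ converges uniformly in $\Omega$ to $U_g$, where $g\in\R\setminus\{-1,1\}$, then $g=g_*$.
\end{itemize}
The number $\nu_0$ and the implicit constants depend only on $\Omega$ and $\alpha$.
\end{thm}

We know of no earlier derivation from the Navier--Stokes equations of the limiting lift on a smooth fixed body without symmetry. The lift is nonzero for every inclined ellipse with constant slip length. It also depends on $\alpha$, so that for slip walls no purely inviscid principle can predict it (Remark \ref{examples}). The drag formula in \eqref{forces} is the one given formally by Levich's dissipation argument \cite{Lv}.

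\begin{rem}[What is not proved]
The theorem does not cover no-slip walls or intermediate Reynolds numbers. Its second part does not exclude rotational limits, and it leaves out the two values $g=\pm1$, at which the stagnation points merge.
\end{rem}

Our starting point is the work of Drivas, Nguyen and Nobili \cite{DNN} on convection between Navier-slip plates. Following \cite{LNP}, they read the slip condition as a Dirichlet condition for the vorticity and bound the vorticity by comparison, and they estimate the heat flux with a background profile \cite{DC} that varies only in the boundary layers. Here the vorticity also plays the role of the temperature. The pressure is single-valued exactly when the total vorticity flux, the analogue of the Nusselt number, vanishes. With a profile adapted to the streamlines we show that this flux is $\sqrt{\nu/\pi}\,(\I(g)+o(1))$, which makes Howarth's criterion rigorous in our setting (Proposition \ref{flux}).

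The comparison argument meets two obstacles. In the wake, a positive barrier decays too slowly for the Biot--Savart integral to converge. We gain the missing decay from a subsolution built from the Bernoulli function (Proposition \ref{wake}). Within distance $\nu^{1/4}$ of the rear stagnation point, the boundary layer changes the flow at leading order, as in the formal analysis of Harper \cite{Ha}, and an eddy could trap vorticity. We truncate the vorticity near its expected profile, apply Schauder's theorem, and use the sliding method \cite{BN} to show that no eddy forms. The truncation then turns out to be inactive.

\section{Vorticity Identities and Uniform Bounds}

Throughout, $\nu$ is small and $\lambda:=\log(1/\nu)$. Constants may depend on $\Omega$, $\alpha$ and a compact subinterval of $(-1,1)$ containing $g$. We work in $D=\{|z|>1\}$ and write
\[
z=re^{i\theta},\quad \rho=\log r,\quad \na^\perp=(\p_2,-\p_1),\quad J=|\Phi'|^2,\quad A=\frac{(2\kappa+\alpha)\circ\Phi}{|\Phi'|},\quad M=5\max A .
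\]
Then $J\asymp1$ and $A\ge0$. Also $A\not\equiv0$, since $\int\kappa\,\rmd s=2\pi$. To a function $\psi$ on $D$ we associate
\[
v=\na^\perp\psi,\qquad L=v\cdot\na-\nu\Delta,\qquad \eta=\psi/\sqrt\nu .
\]
All our $\psi$ vanish on $\{r=1\}$ and have bounded Laplacian, so they lie in $W^{2,4}_{\rm loc}(\overline D)$. Maximum principles are used in this class.

\begin{prop}[Vorticity formulation]\label{vort}
The field $u=\na^\perp(\psi\circ\Phi^{-1})$ is a smooth solution of \eqref{e1}--\eqref{e3} if and only if, for some $\omega\in C(\overline D)$,
\begin{gather}
L\omega=0\ \text{ in }D,\qquad \omega=A\psi_\rho\ \text{ on }\{r=1\},\qquad \omega\to0\ \text{ at infinity},\label{v1}\\
\Delta\psi=J\omega\ \text{ in }D,\qquad v\to e_1\ \text{ at infinity},\label{v2}\\
P:=\int_0^{2\pi}(\omega\psi_\theta-\nu\omega_\rho)\,\rmd\theta=0 .\label{v3}
\end{gather}
Under \eqref{v1} alone, $P$ does not depend on $r>1$, and if $P=0$ there is a function $B$ with
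\begin{equation}\label{bern}
\na B=\omega\na\psi+\nu\na^\perp\omega,\qquad LB=-\nu\omega\Delta\psi .
\end{equation}
\end{prop}

\begin{proof}
The field $\omega\na\psi+\nu\na^\perp\omega$ is curl free exactly when $L\omega=0$, and $P$ is its period. The formula for $LB$ follows from $v\cdot\na B=\nu\na\psi\cdot\na\omega$ and $\Delta B=\na\psi\cdot\na\omega+\omega\Delta\psi$. Now let $\omega=(\p_2u_1-\p_1u_2)\circ\Phi$. The momentum equation is the first identity in \eqref{bern} with $B=(p+|u|^2/2)\circ\Phi$, and this identity is conformally invariant. For a tangent field we have $\p_2u_1-\p_1u_2=2(\DD u\,n)\cdot\tau+2\kappa\,u\cdot\tau$ on the wall, which gives the boundary condition. Interior estimates show that $u\to e_1$ implies $\omega\to0$. Conversely, Schauder estimates applied alternately to \eqref{v1} and \eqref{v2} give smoothness.
\end{proof}

If \eqref{v1} holds and $h\in W^{2,4}(D)$ has bounded support and equals $1$ on the wall, then
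\begin{equation}\label{green}
P=-\int_D\omega\,(v\cdot\na h+\nu\Delta h)-\nu\int_{\{r=1\}}\omega h_\rho\,\rmd\theta .
\end{equation}
To see this, integrate $hL\omega$ over $\{\rho>\rho_1\}$ and let $\rho_1\to0$, noting that $\rho\na\omega\to0$ by continuity of $\omega$ and interior estimates. We will also use the chain rule for functions $H(\theta,\eta)$:
\begin{equation}\label{chain}
r^2(v\cdot\na\pm\nu\Delta)H=-\psi_\rho H_\theta\pm\Big[(\psi_\rho^2+\psi_\theta^2)H_{\eta\eta}+\sqrt\nu\,\big(r^2\Delta\psi\,H_\eta+2\psi_\theta H_{\theta\eta}\big)+\nu H_{\theta\theta}\Big].
\end{equation}

The stream function of $U_g$ is
\[
\psi_g=\operatorname{Im}w=2\sinh\rho\,\sin\theta+2g\rho,\qquad w=z+z^{-1}+2ig\log z .
\]
Put $v_g=\na^\perp\psi_g$ and $q(\theta)=\p_\rho\psi_g|_{r=1}=2(\sin\theta+g)$. For $|g|<1$ the rear and front stagnation points are $z_\pm=e^{i\theta_\pm}$, where $\theta_+=-\arcsin g$ and $\theta_-=\pi-\theta_+$. Taking $\theta\in[\theta_--2\pi,\theta_-]$, we have
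\[
t(\theta):=t_g=\int_{\theta_+}^\theta q\in[0,8\pi],\qquad \I(g)=\int Aq|q|\,t^{-\frac12}\,\rmd\theta .
\]

\begin{lemma}\label{root}
We have $q^2\le6t$. The function $\I$ is continuous, strictly increasing and changes sign.
\end{lemma}

\begin{proof}
On each of the two arcs between $z_+$ and $z_-$, the function $|q|=4|\sin\frac{\theta-\theta_+}2|\,|\sin\frac{\theta-\theta_-}2|$ is a product of two nonnegative concave functions. Hence $|q|^{1/2}$ is concave there, and
$t\ge\frac13q(\theta)(\theta-\theta_+)\ge q^2/6$.
So $j=q|q|t^{-1/2}$ satisfies $|j|\le\sqrt6|q|$ and is continuous in $g$. Where $q\ne0$,
\[
\p_gj=|q|\,t^{-\frac12}\big(4-q\,(\theta-\theta_+)/t\big)\ge|q|\,t^{-\frac12}>0 .
\]
As $g\to1$ the negative part of $j$ tends to zero, while $j\ge q^2/\sqrt{8\pi}$ where $q>0$. Thus $\I>0$ near $g=1$. In the same way $\I<0$ near $g=-1$.
\end{proof}

\begin{rem}\label{examples}
Consider the ellipse $\Phi(z)=z+me^{2i\gamma}/z$ with $0<m<1$, $-\frac\pi2<\gamma<0$ and $\alpha$ constant. Then $A=2(1-m^2)|\Phi'|^{-4}+\alpha|\Phi'|^{-1}$ is $\pi$-periodic and $A(\theta)<A(-\theta)$ on $(0,\frac\pi2)$. Therefore
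\[
\I(0)=2\int_0^{\pi/2}\big(A(\theta)-A(-\theta)\big)\sin^2\theta\,\big(\csc\tfrac\theta2-\sec\tfrac\theta2\big)\,\rmd\theta<0,
\]
and $g_*>0$. For the disc, $g_*=0$ if $\alpha$ is constant, whereas $g_*<0$ if $\alpha(\theta)>\alpha(-\theta)$ on $(0,\pi)$.
\end{rem}

Let $d=\min_\pm|z-z_\pm|$, so that $|v_g|\asymp\min\{d,1\}$. The velocity potential is multivalued, and we replace it by
\[
X=\operatorname{Re}\int w'(z)\,\frac{z-ig}{z+ig}\,\rmd z,\qquad\text{normalized by }\min_{1\le r\le2}X=1 .
\]
The integrand is $1+O(z^{-2})$, so $X$ is single-valued and harmonic. Since $\operatorname{Re}\frac{z-ig}{z+ig}=\frac{r^2-g^2}{|z+ig|^2}\gtrsim1$,
\begin{equation}\label{X}
|\na X|\asymp|v_g|,\qquad v_g\cdot\na X\gtrsim|v_g|^2,\qquad \na X=e_1+O(r^{-2}).
\end{equation}
In particular $|X-X(z_\pm)|\lesssim|z-z_\pm|^2$. Integrating along streamlines gives $X-X(z_-)\gtrsim|z-z_-|^2$ on the wall. It also gives $\pm(X-X(z_\pm))\gtrsim\rho^2$, for small $\rho$, on the streamline of $v_g$ that meets the wall at $z_\pm$.

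\begin{prop}[Vorticity flux]\label{flux}
Fix $|g|<1$. Suppose that along a sequence $\nu\to0$ we have \eqref{v1}, $|\Delta\psi|\lesssim1$ and $\|v-v_g\|_{L^\infty(D)}\to0$. Then $\nu^{-1/2}P\to\pi^{-1/2}\I(g)$.
\end{prop}

\begin{proof}
The maximum principle gives $|\omega|\le M$. Fix a small $\ve>0$. Implicit constants below do not depend on $\ve$.

We first show that little vorticity is present near the front stagnation point:
\begin{equation}\label{upstream}
|\omega|\le C\ve+f\quad\text{on }\{|z-z_-|\le5\ve\},\qquad\text{where }\|f\|_{L^2(r<2)}=o(\nu).
\end{equation}
Choose $X_0=X(z_-)+C_0\ve^2$ so that $X\le X_0-\ve^2$ on this set, and let $b=C\ve+Me^{(X-X_0)/\sqrt\nu}$. Wall points with $X\le X_0$ lie within $O(\ve)$ of $z_-$, so $|\omega|<b$ on the wall if $C$ is large. Hence $f=(|\omega|-b)_+$ has compact support in $D\cap\{X\le X_0\}$. There $Lb\ge0$ by \eqref{X}, except within $o(1)$ of $z_-$, where $|Lb|\lesssim\nu^{-1/2}e^{-\ve^2/\sqrt\nu}$. Testing $L(\pm\omega-b)=-Lb$ with $(\pm\omega-b)_+$ gives $\nu\|\na f\|_{L^2}^2\lesssim\nu^{-1/2}e^{-\ve^2/\sqrt\nu}$. Poincar\'e's inequality yields \eqref{upstream}.

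Let $\chi(\theta)$ be a cutoff equal to $1$ within $\ve$ of $\theta_\pm$ and to $0$ beyond $2\ve$. Let $\chi_1(\rho)$ equal $1$ for $\rho\le\ve$ and $0$ for $\rho\ge2\ve$. We apply \eqref{green} with the background profile
\[
h=\chi_1\big[(1-\chi)H_0+\chi H_1\big],\qquad H_0=\operatorname{erfc}\frac{|\eta|}{2\sqrt{t(\theta)}},\qquad H_1=e^{-\eta^2/\ve^2}.
\]
Let $\mathcal Q_\pm=\{\rho\le2\ve,\ |\theta-\theta_\pm|\le\ve\}$. In the rest of $\{\rho\le2\ve\}$ we have $\psi_\rho/q\asymp1$. So $\eta$ has the sign of $q$ there, and $h\in W^{2,4}$. The wall term in \eqref{green} is
\[
\sqrt{\nu/\pi}\int(1-\chi)A\psi_\rho^2\operatorname{sgn}(q)\,t^{-\frac12}\,\rmd\theta=\sqrt{\nu/\pi}\,\big(\I(g)+O(\ve)+o(1)\big).
\]
It remains to bound the bulk term by $(C\ve+o(1))\sqrt\nu$.

Outside $\mathcal Q_\pm$ we use $(\theta,\eta)$ as coordinates, with $\rmd\rho=\sqrt\nu\,\rmd\eta/|\psi_\rho|$. For fixed $\eta$ we have $\psi_\rho\to q$ and $\psi_\theta\to0$. Moreover $\p_\theta H_0=q\,\p_\eta^2H_0$. By \eqref{chain} and dominated convergence, this region contributes at most
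\[
\sqrt\nu\iint|\omega|\big(|\chi'|\,|H_0-H_1|+\chi|q|\,|H_1''|\big)\,\rmd\eta\,\rmd\theta+o(\sqrt\nu).
\]
The second term integrates to $O(\ve)$. So does the first: near $\theta_+$ because $t\lesssim\ve^2$, and near $\theta_-$ by \eqref{upstream}.

In $\mathcal Q_\pm$ we have $h=\chi_1H_1$ and $|\na\psi|\lesssim\ve$. Since $\psi$ is monotone in $\theta$ on the support of $\chi_1'$, the term $r^2v\cdot\na h=\chi_1'\psi_\theta H_1$ contributes $O(\ve\sqrt\nu)$. Next, $\nu\Delta h=\chi_1H_1''|\na\psi|^2+O(\sqrt\nu/\ve)$, and $|\mathcal Q_\pm|\lesssim\ve^2$. Finally, let $H_2(\eta)=\int_0^\eta|H_1''|=O(1/\ve)$, and let $\chi_2$ be a cutoff at scale $\ve$ equal to $1$ on $\mathcal Q_\pm$. As $H_2(\eta)$ vanishes on the wall,
\[
\int\chi_2|H_1''||\na\psi|^2=-\sqrt\nu\int H_2(\eta)\,\na\cdot(\chi_2\na\psi)\lesssim\ve\sqrt\nu.\qedhere
\]
\end{proof}

We now introduce the class in which solutions will be found. Consider the Banach space of $\vp\in C^1(\overline D)$ which vanish on the wall and satisfy $\na\vp\to0$ at infinity, with norm $\|\vp\|=\|\na\vp\|_{L^\infty}$. In it, let
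\[
\mathcal C=\big\{\vp:\ \|\vp\|\le\ve_0,\ \ |\Delta\vp|\le J\min\{M,\lambda^2r^{-\frac12}\}\big\},\qquad \ve_0=\frac1{2C_*},
\]
where $C_*$ is a large constant. For $\psi=\psi_g+\vp$ with $\vp\in\mathcal C$, put $d_0=C_*(\|\vp\|+\nu^{1/4})\le1$ and
\[
R=\sqrt{X^2+\psi^2},\qquad S=R-X,\qquad W=(1+R)^{-\beta}e^{-kS/\nu},\qquad E=(W/r)^{\frac12}.
\]
The small constants $k\le\frac1{8\pi}$ and $\beta$ are fixed in the next lemma. Since $1+R\asymp r$ and $S(R+X)=\psi^2$,
\begin{equation}\label{Ebd}
E\lesssim r^{-\frac{1+\beta}2}e^{-c\psi^2/(\nu r)}\ \text{ in }D,\qquad E\gtrsim e^{-\eta^2/32\pi}\ \text{ for }r\le2 .
\end{equation}

\begin{lemma}[Vorticity bounds]\label{barrier}
For suitable $k,\beta,C_*>0$ we have $LW\gtrsim|v_g|^2W/R$ on $\{d\ge d_0,\ R>0\}$. Problem \eqref{v1} has a unique solution, and $|\omega|\le\min\{M,C(\nu)W\}$. If $\|\vp\|\lesssim\nu^{1/4}$, then $|\omega|\lesssim W$.
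\end{lemma}

\begin{proof}
Let $a$ be the Gram matrix of $\na X$ and $\na\psi$. For $d\ge d_0$ and $C_*$ large, its trace is $O(|v_g|^2)$ and its determinant is $(v\cdot\na X)^2$, with $v\cdot\na X\asymp|v_g|^2$. So both eigenvalues are comparable to $|v_g|^2$. Write $W=e^{-\phi}$ and let $\na'$ be the gradient in $(X,\psi)$. Then
\[
LW/W=-\phi_X\,v\cdot\na X+\nu\,a:\na'^2\phi-\nu\,a\na'\phi\cdot\na'\phi+\nu\phi_\psi\Delta\psi .
\]
The function $S$ is convex in $(X,\psi)$, with $S_X=-S/R$, $|\na'S|^2=2S/R$ and $\operatorname{tr}\na'^2S=1/R$. Also $\na'^2\log(1+R)\ge-(1+R)^{-2}$. Hence
\[
\frac{R\,LW}{W}\ge|v_g|^2\Big[(ck-Ck^2)\frac S\nu+ck-C\beta\Big]-C\sqrt{\nu r}\,|\Delta\psi|\Big(1+\frac S\nu\Big).
\]
Fix $k$ small, and then $\beta\ll k$. The factor $\sqrt{\nu r}|\Delta\psi|$ is $O(\sqrt\nu)$ for $d\le1$ and $O(\lambda^2\sqrt\nu)$ for $d\ge1$. So the last term is absorbed when $C_*$ is large.

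Solve \eqref{v1} on large annuli with zero outer data. Comparison gives $|\omega|\le M$ and $|\omega|\le MW/\min_\Sigma W$, where $\Sigma=\{r=1\}\cup\{d\le d_0\}\cup\{R=0\}$. Passing to the limit gives a solution, which is unique by the maximum principle. If $\|\vp\|\lesssim\nu^{1/4}$, then $S\lesssim\nu$ on $\Sigma$, and so $\min_\Sigma W\gtrsim1$.
\end{proof}

The decay of $W$ along the wake is slow. When the flux vanishes we can do better.

\begin{prop}[Decay in the wake]\label{wake}
If $\|\vp\|\lesssim\nu^{1/4}$ and $P=0$, then $|\omega|\lesssim E$. If in addition $\Delta\psi=J\omega$, then $\|\omega\|_{L^2(D)}^2\lesssim\lambda\sqrt\nu$.
\end{prop}

\begin{proof}
For a large constant $R_0$, the differential of $(X,\psi)$ is close to the identity on $\{R\ge R_0\}$, and $(X,\psi)$ are bi-Lipschitz coordinates there. We work in this region. Gradient estimates on discs of radius $\nu$ give $\nu|\na\omega|\lesssim W$, so $|\na B|\lesssim W$. Normalize $B$ to vanish at the end of the ray $\{\psi=0,\ X\to-\infty\}$. Integrate along this ray and then along a circle $R={\rm const}$, on which $S=R(1-\cos\vartheta)$ with $\vartheta$ the polar angle. This gives $|B|\lesssim\sqrt{\nu R}\,e^{-3kS/4\nu}$. Thus
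\begin{equation}\label{Qcrude}
Q:=10B^2+\nu r\omega^2\lesssim\nu R\,e^{-3kS/2\nu}.
\end{equation}
By \eqref{bern}, $|\na B|^2\ge\frac38\omega^2-\nu^2|\na\omega|^2$. Together with Young's inequality this gives
\begin{align*}
L(B^2)&=-2\nu B\omega\Delta\psi-2\nu|\na B|^2\le-\tfrac12\nu\omega^2+2\nu^3|\na\omega|^2+4\nu|\Delta\psi|^2B^2,\\
L(r\omega^2)&=\omega^2Lr-2\nu r|\na\omega|^2-4\nu\omega\,\p_r\omega\le3\omega^2-\nu r|\na\omega|^2 .
\end{align*}
Consequently
\begin{equation}\label{LQ}
LQ\le-2\nu\omega^2+40\nu|\Delta\psi|^2B^2\le VQ,\qquad V:=C\nu\lambda^4/r .
\end{equation}
Both $W$ and $e^X$ are positive supersolutions of $L-V$. By \eqref{Qcrude}, for $C_1$ large and any $\ve>0$, the quotient $Q/(C_1\nu W+\ve e^X)$ is at most $1$ on $\{R=R_0\}$. It tends to zero at infinity, because either $S\ge R/2$ or $X\ge R/2$. By the maximum principle it is at most $1$ everywhere. Letting $\ve\to0$ gives $Q\lesssim\nu W$, and so $|\omega|\lesssim E$. For $R\le R_0$ this bound follows from $|\omega|\lesssim W$.

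If $\Delta\psi=J\omega$, then \eqref{LQ} and $B^2\lesssim\nu$ give $LQ\le-\nu\omega^2$. Multiply by $\chi e^{-\ve X}$, where the fixed cutoff $\chi(r)$ is supported in $\{R>R_0\}$ and equals $1$ near infinity. The function $Qe^{-\ve X}$ decays exponentially, and $(v\cdot\na+\nu\Delta)e^{-\ve X}\le0$. Integrating by parts and letting $\ve\to0$, we get
\[
\nu\int\chi\omega^2\lesssim\int_{\operatorname{supp}\na\chi}Q\lesssim\nu\int_{\operatorname{supp}\na\chi}W .
\]
By \eqref{Ebd} and Lemma \ref{layer}, the integral of $W$ over any fixed bounded set is $O(\lambda\sqrt\nu)$. Since also $\omega^2\lesssim W$, the claim follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

Lemma \ref{root} provides $g_*$. We begin with the second part of the theorem, which is now short. For the given solutions $P=0$, and $\omega$ is uniformly bounded by the maximum principle. If $|g|<1$, Proposition \ref{flux} gives $\I(g)=0$.

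If $g>1$, then $\psi_\rho\ge c>0$ in a fixed collar of the wall, and we argue as in \cite{Wo}. In \eqref{green} take $h=H(\psi)$ in the collar and $h=0$ outside, where $H$ is smooth, $H(0)=1$, $H'(0)<0$, $H'\le0$, and $H$ vanishes beyond a small positive value. Then
\[
\int\omega H''|\na\psi|^2=\int|H'|J\omega^2+|H'(0)|\int_{\{r=1\}}A\psi_\rho^2\,\rmd\theta ,
\]
the area integrals being over the collar. The left side tends to zero, because $J\omega=\Delta(\psi-\psi_g)\rightharpoonup0$ and $\na\psi$ converges uniformly. The right side stays away from zero, a contradiction. For $g<-1$ use $H(-\psi)$.

We turn to existence. Fix $-1<g_1<g_*<g_2<1$ and let $g\in[g_1,g_2]$. For $\theta$ in the closure of the arc $\{\pm q>0\}$ and for $\pm\eta>0$, define the boundary layer profile
\begin{equation}\label{Z}
Z(\theta,\eta)=\int (Aq)(\theta')\,\mathcal K\big(t(\theta')-t(\theta),\eta\big)\,|q(\theta')|\,\rmd\theta',\qquad
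\mathcal K(t,\eta)=\frac{|\eta|\,e^{-\eta^2/4t}}{2\sqrt\pi\,t^{3/2}} .
\end{equation}
The integral is over the part of that arc where $t(\theta')>t(\theta)$. Since $\mathcal K$ is the Poisson kernel of the heat equation on a half-line, $Z_\theta+qZ_{\eta\eta}=0$ and $Z(\theta,0)=Aq$. The profile arriving at the rear is $F(\eta):=Z(\theta_+,\eta)$, $\eta\in\R$. It is continuous in $(\eta,g)$, and
\begin{equation}\label{F}
F(0)=0,\qquad |F|\le Me^{-\eta^2/32\pi},\qquad -C\le F'(\eta)\le C\log(2+1/|\eta|).
\end{equation}
To check the last bounds, note that $0\le\pm Aq\lesssim\sqrt t$ by Lemma \ref{root}. Differentiating \eqref{Z}, we find that $F'$ lies between $-C\int_0^{8\pi}\eta^2t^{-2}e^{-\eta^2/4t}\rmd t$ and $C\int_0^{8\pi}t^{-1}e^{-\eta^2/4t}\rmd t$.

Put $F_+=F$, $F_-=0$, $N_\pm=\{z\in D:|z-z_\pm|<\nu^{1/6}\}$, and $[a]_b=\max\{-b,\min\{a,b\}\}$. Given $\vp\in\mathcal C$, let $\omega$ solve \eqref{v1} and define the truncated vorticity
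\[
\tilde\omega=\begin{cases}F_\pm(\eta)+[\,\omega-F_\pm(\eta)\,]_{\min\{\lambda^{-2},\,\lambda^2E\}}&\text{in }N_\pm,\\[2pt]
[\,\omega\,]_{\lambda^2E}&\text{elsewhere.}\end{cases}
\]
Since $\min\{\lambda^{-2},\lambda^2E\}\le\sqrt E$, we have
\begin{equation}\label{trunc}
|\tilde\omega|\le\min\{M,\lambda^2r^{-\frac12}\},\qquad |\tilde\omega|\lesssim e^{-c\eta^2}\ \text{ in }N_\pm,\qquad |\tilde\omega|\le\lambda^2E\ \text{ elsewhere}.
\end{equation}
Let $\G$ be the inverse Laplacian defined in \eqref{G}.

\begin{prop}[Truncated problem]\label{fixed}
For every small $\nu$ there are $\vp\in\mathcal C$ and $g=g_\nu$ such that
\[
\Delta\psi=J\tilde\omega,\qquad P=0,\qquad\|\vp\|\lesssim\nu^{\frac14}.
\]
Moreover $g_\nu\to g_*$ as $\nu\to0$.
\end{prop}

\begin{proof}
Consider the map on $\mathcal C\times[g_1,g_2]$ given by
\[
(\vp,g)\mapsto\Big(\varsigma\,\G(J\tilde\omega),\ \max\{g_1,\min\{g-P,g_2\}\}\Big),\qquad \varsigma=\min\Big\{1,\frac{\ve_0}{\|\G(J\tilde\omega)\|}\Big\}.
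\]
By \eqref{Ebd}, \eqref{trunc} and Lemma \ref{layer}, the region $\{d\ge\ell\}$ contributes at most $C(\nu)\ell^{-\beta/2}\log\ell$ to $\|\G(J\tilde\omega)\|$ when $\ell$ is large. For fixed $\ell$, the remaining part has a gradient which is bounded in $C^{1/2}$ and is $O(1/r)$. So the range is a precompact subset of $\mathcal C\times[g_1,g_2]$. By Lemma \ref{barrier}, elliptic estimates and uniqueness, $\omega\in C^1_{\rm loc}(D)$ depends continuously on $(\vp,g)$. Hence the map is continuous, and Schauder's theorem gives a fixed point.

We claim that $\|\vp\|\lesssim\nu^{1/4}$ at a fixed point. Sum Lemma \ref{layer} over dyadic $\ell\ge d_0$. The sets $N_\pm$ contribute $O(\nu^{1/4})$ and their complement $O(\lambda^3\nu^{1/3})$. Therefore
\begin{equation}\label{split}
\|\vp\|\le C\nu^{\frac14}+\big\|\G(\mathbf 1_{\{d<d_0\}}\Delta\psi)\big\| .
\end{equation}
Suppose that $\|\vp\|/\nu^{1/4}\to\infty$ along a sequence $\nu\to0$, so that $d_0\asymp\|\vp\|$. The functions
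\[
\Psi(s,y)=d_0^{-2}\,\psi\big(z_\pm e^{d_0(y+is)}\big),\qquad y>0,\quad s^2+y^2<4,
\]
are bounded in $C^1$ and have bounded Laplacians. A subsequence converges uniformly to some $\Psi_\infty\in W^{2,4}_{\rm loc}$. Where $\Psi_\infty\ne0$ we have $|\eta|\gtrsim d_0^2/\sqrt\nu\to\infty$, so $\Delta\Psi\to0$ there by \eqref{trunc}. The factor $\lambda^2$ in \eqref{trunc} is harmless, since it occurs only if $d_0\gtrsim\nu^{1/6}$. On $\{\Psi_\infty=0\}$ the second derivatives of $\Psi_\infty$ vanish almost everywhere. Thus $\Delta\Psi\rightharpoonup0$ weakly-$*$ in $L^\infty$.

In the same variables, the kernels $d_0\na_zG(z,\cdot)$ are harmonic away from $z$ and bounded by a multiple of the inverse distance to $z$. They therefore form a precompact family in $L^1$, as $z$ and $\nu$ vary. It follows that the last term in \eqref{split} is $o(d_0)$. This contradiction proves the claim. In particular $\|\vp\|<\ve_0$, which forces $\varsigma=1$.

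If $P\neq0$ at a fixed point, then either $g=g_1$ and $P>0$, or $g=g_2$ and $P<0$. Since $\I(g_1)<0<\I(g_2)$, Proposition \ref{flux} excludes both cases for small $\nu$. So $P=0$. By the same proposition, every limit point of $g_\nu$ is a zero of $\I$.
\end{proof}

From now on $\psi$ is given by Proposition \ref{fixed}. Proposition \ref{wake} gives $|\omega|\lesssim E$, and $|F_\pm(\eta)|\lesssim E$ in $N_\pm$ by \eqref{Ebd} and \eqref{F}. So $\tilde\omega=\omega$ will follow once we prove that, for small $\nu$,
\begin{equation}\label{goal}
|\omega-F_\pm(\eta)|\le\lambda^{-2}\quad\text{in }N_\pm .
\end{equation}
It is enough to show that every sequence $\nu\to0$ has a subsequence along which \eqref{goal} eventually holds. Constants in the next three lemmas may depend on this subsequence. Let $\sigma=2\sqrt{1-g_*^2}$.

\begin{lemma}[No eddies]\label{noeddy}
Along a subsequence, for every $K$ there is $c_K>0$ such that, for small $\nu$,
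\[
\psi_\theta\ge c_K\rho-\nu\ \text{ if }|z-z_+|\le K\nu^{\frac14},\qquad -\psi_\theta\ge\tfrac\sigma2\rho-\nu\ \text{ if }|z-z_-|\le K\nu^{\frac14}.
\]
Moreover $|\psi_\theta|\lesssim(1+\nu^{-1/4}d)(\rho+\nu)$ for $r\le2$.
\end{lemma}

\begin{proof}
Write $z=z_\pm\exp(\nu^{1/4}(y+is))$ and regard $\eta$ as a function of $(s,y)$. In these variables, in $N_\pm$,
\[
\Delta\eta=r^2JF_\pm(\eta)+O(\lambda^{-2}),\qquad \eta(s,0)=0 .
\]
On bounded sets $|\na(\eta\mp\sigma sy)|\le C+o(1)$, with $C$ independent of the set. By \eqref{F}, $F$ is bounded in $C^{1/2}$. We apply Lemma \ref{decomp} on half-discs, noting that $y\log(2+1/y)\lesssim\lambda(y+\nu)$. It gives $\eta=\eta'+\eta''$, where $\eta'$ is bounded in $C^{2,1/2}$, $\eta''\to0$ and $|\p_s\eta''|\lesssim\lambda^{-1}(y+\nu)$. Along a diagonal subsequence, $\eta'$ converges in $C^2$ to a solution in the half-plane of
\[
\Delta\bar\eta=J(z_\pm)F_\pm(\bar\eta),\qquad\bar\eta(s,0)=0,\qquad|\na(\bar\eta\mp\sigma sy)|\le C,
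\]
with $g=g_*$. Since $\eta'_s$ vanishes on $y=0$, we have $\eta'_s/y\to\bar\eta_s/y$ uniformly on the half-disc. At the rear, Lemma \ref{slide} shows that $\bar\eta_s/y$ has a positive lower bound on bounded sets. At the front, reflection and Liouville's theorem give $\bar\eta_s=-\sigma y$. As $\psi_\theta=\nu^{1/4}\eta_s$ and $\rho=\nu^{1/4}y$, the first two inequalities follow.

The last bound is clear for $\psi_g$, and for $\vp$ when $\rho\ge\nu^{1/4}$. For $\rho\le\nu^{1/4}$, apply Lemma \ref{decomp} to $\vp/\sqrt\nu=O(y)$ on a half-disc of radius $2$ in $(s,y)$. If the half-disc lies in $N_\pm$, take $f_1=r^2JF_\pm(\eta)$, whose $C^{1/2}$ norm is $O(1+\nu^{-1/4}d)$. Otherwise take $f_1=0$ and use $\lambda\lesssim\nu^{-1/4}d$.
\end{proof}

The next lemma expresses that fluid stays near the obstacle for a time $O(\lambda^2)$ at most.

\begin{lemma}[Residence time]\label{time}
There are smooth functions $Y$ and $b$ such that
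\begin{gather*}
|Y-X|\lesssim\lambda\sqrt\nu,\qquad|\na Y|\lesssim1,\qquad LY\gtrsim|v_g|^2+\sqrt\nu\qquad\text{in }D,\\
0\le b\lesssim\lambda^2,\qquad Lb\ge1\qquad\text{for }r\le2 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\gamma_+=\log(\rho+\sqrt\nu)$, $\gamma_-=-\frac12\log(\rho^2+6\nu/\sigma)$ and $T=\rho^2/(\rho^2+6\nu/\sigma)$. We have $r^2L\gamma_\pm=\psi_\theta\gamma_\pm'-\nu\gamma_\pm''$. For $|z-z_\pm|\le K\nu^{1/4}$, Lemma \ref{noeddy} gives
\[
r^2L\gamma_+\ge\frac{c_K\rho-\nu}{\rho+\sqrt\nu}+\frac{\nu}{(\rho+\sqrt\nu)^2},\qquad
r^2L\gamma_-\ge\frac\sigma2T+\frac\sigma6(1-T)(1-2T)-o(1)\ge\frac\sigma7 .
\]
Let $\gamma=\chi_+\gamma_++\chi_-\gamma_-$, where $\chi_\pm$ are fixed cutoffs equal to $1$ near $z_\pm$, with disjoint supports in $\{r<2\}$. For each $K$ and small $\nu$ we then have $L\gamma\ge c_K'>0$ on $\{d\le K\nu^{1/4}\}$. The last bound in Lemma \ref{noeddy} gives $|L\gamma|\lesssim1+\nu^{-1/4}d$.

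By \eqref{X}, $LX\ge c_1|v_g|^2-C_1\sqrt\nu$. Choose $K_1$ so that $LX\ge\frac12c_1|v_g|^2$ for $d\ge K_1\nu^{1/4}$, and set
\[
Y=X+K_0\sqrt\nu\,\gamma,\qquad K_0=(C_1+1)/c'_{K_1}.
\]
Then choose $K_2\ge K_1$ so that $K_0\sqrt\nu|L\gamma|\le\frac14c_1|v_g|^2$ for $d\ge K_2\nu^{1/4}$. The lower bound on $LY$ holds for $d\le K_1\nu^{1/4}$ and for $d\ge K_2\nu^{1/4}$ by these choices. In between it holds because $L\gamma\ge0$.

Let $\Theta(x)=\operatorname{arsinh}(x/(\lambda\sqrt\nu))$. Since $\nu|\Theta''|\le\lambda^{-1}\sqrt\nu\,\Theta'$, for $r\le2$ we have
\[
L\,\Theta\big(Y-X(z_\pm)\big)\gtrsim\frac{d^2+\sqrt\nu}{|z-z_\pm|^2+\lambda\sqrt\nu}.
\]
So $b_0=\sum_\pm\Theta(Y-X(z_\pm))$ satisfies $Lb_0\gtrsim1/\lambda$ and $|b_0|\lesssim\lambda$. Take $b=C\lambda(b_0+C\lambda)$.
\end{proof}

\begin{lemma}\label{profile}
We have $|\omega-F_\pm(\eta)|\lesssim\lambda^{-3}$ in $N_\pm$.
\end{lemma}

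\begin{proof}
Set $\ve=\lambda^{-5}$ and $\delta=\nu^{1/8}$. Define $Z^\ve$ by \eqref{Z} with $A$ multiplied by a cutoff which vanishes within $\ve$ of $\theta_\pm$ and equals $1$ beyond $2\ve$. Let $F^\ve$ be a mollification of $F$ at scale $\ve^2$. Then $|Z^\ve-Z|+|F^\ve-F|\lesssim\ve$, both functions are $O(e^{-c\eta^2})$, and $Z^\ve=0$ within $\ve$ of $\theta_-$. Their derivatives up to second order are bounded by a power $\lambda^m$. For $Z^\ve$ this holds because derivatives in $t$ fall on the smooth boundary data and control those in $\eta$ through the heat equation.

Let $\chi(\theta)$ equal $1$ within $\delta$ of $\theta_+$ and $0$ beyond $2\delta$. In the collar $\{0<\rho<\delta\}$ put
\[
\omega^a=\chi F^\ve(\eta)+(1-\chi)Z^\ve(\theta,\eta).
\]
In the collar $\psi_\rho=q+O(\nu^{1/4})$ and $\psi_\theta=O(\delta)$. In particular $\eta$ has the sign of $q$ when $|\theta-\theta_\pm|\ge\delta$, so $\omega^a$ is well defined. By \eqref{chain},
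\[
r^2L\omega^a=-q\chi'\,(F^\ve-Z^\ve)-q^2\chi F^\ve_{\eta\eta}+O(\delta\lambda^m)=O(\ve),
\]
because $|q|\lesssim\delta$ and $|F^\ve-Z^\ve|\lesssim\ve$ on the support of $\chi$. On the wall, $|\omega-\omega^a|\lesssim\ve$.

It remains to examine $\{\rho=\delta\}$. Let $\mu=\nu^{-1/3}$. Lemma \ref{time} gives $Le^{\mu Y}\ge0$ and $\mu|Y-X|\to0$. Since $X\ge X(z_-)$ on the wall, comparison yields
\begin{equation}\label{front}
|\omega|\le2Me^{\mu(Y-X(z_-))}\quad\text{in }D.
\end{equation}
At points of $\{\rho=\delta\}$ with $|\psi|\ge\nu^{1/3}$, both $\omega$ and $\omega^a$ are $O(e^{-c\nu^{-1/3}})$. The other points have $|q|\lesssim\nu^{5/24}=o(\delta)$. They therefore lie within $o(\delta)$ of the streamline of $v_g$ that meets the wall at $z_+$ or $z_-$, and satisfy $\pm(X-X(z_\pm))\ge c_2\delta^2$ accordingly. Note that $\mu\delta^2=\nu^{-1/12}$. At such points near $z_-$ we have $\omega^a=0$, and $|\omega|\le\ve$ by \eqref{front}. At those near $z_+$, the exponential in the next display is at least $\frac12$. The maximum principle in the collar now gives
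\[
|\omega-\omega^a|\lesssim\ve(1+b)+e^{\mu(Y-X(z_+)-c_2\delta^2)} .
\]
In $N_\pm$ we have $X\le X(z_+)+O(\nu^{1/3})$ and $\omega^a=F_\pm(\eta)+O(\ve)$. The right side is $O(\ve\lambda^2)$ there.
\end{proof}

This proves \eqref{goal}. Hence $\tilde\omega=\omega$ for all small $\nu$, and Proposition \ref{vort} provides a smooth solution $u^\nu$ of \eqref{e1}--\eqref{e3}. The first bound in \eqref{rates} is contained in Proposition \ref{fixed}. The second follows from Proposition \ref{wake} and the div-curl estimate $\|\na f\|_{L^2}\lesssim\|\operatorname{curl}f\|_{L^2}+\|f\|_{L^\infty}$ for divergence free fields tangent to $\p\Omega$.

Finally we compute the force. Let $\Xi$ be a smooth, compactly supported, divergence free field equal to $e_2$ near the obstacle. Testing \eqref{e1} with $\Xi$ gives
\[
\mathsf L=\int_\Omega(u^\nu\otimes u^\nu-2\nu\DD u^\nu):\na\Xi\ \longrightarrow\ \int_\Omega U_{g_*}\otimes U_{g_*}:\na\Xi=4\pi g_* ,
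\]
where the last equality is the Kutta--Joukowski theorem. For the drag we use a theorem of Galdi--Sohr and Sazonov \cite{GaS,Sa}; see also \cite[Ch.~XII]{Ga}. It states that a solution of \eqref{e1} near infinity with finite Dirichlet integral and $u\to e_1$ satisfies there $u-e_1\in L^a$ for all $a>3$, and $p-p_\infty\in L^a$ for all $a>2$ and some constant $p_\infty$. Test \eqref{e1} with $\chi(x/\ell)(u^\nu-e_1)$, where $\chi$ is a cutoff, and let $\ell\to\infty$. The cutoff errors vanish, since $\na[\chi(\cdot/\ell)]\to0$ in $L^a$ for every $a>2$. We obtain
\[
\nu^{-1}\mathsf D=2\int_\Omega|\DD u^\nu|^2+\int_{\p\Omega}\alpha|u^\nu|^2\,\rmd s .
\]
By \eqref{rates} we may pass to the limit. For a potential flow, $2\int_\Omega|\DD U_g|^2=\int_\Omega\Delta|U_g|^2=2\int_{\p\Omega}\kappa|U_g|^2\,\rmd s$. This gives \eqref{forces} and completes the proof of Theorem \ref{main}. \qed

\appendix

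\section{Some elliptic estimates}

We invert the Laplacian in $D$ by
\begin{equation}\label{G}
\G f(z)=\int_DG(z,z')f(z')\,\rmd z',\qquad G(z,z')=\frac1{2\pi}\log\frac{|z|\,|z-z'|}{|z\overline{z'}-1|}.
\end{equation}
The kernel vanishes for $|z|=1$. Since $4\pi\p_zG=(z-z')^{-1}-z^{-1}(z\overline{z'}-1)^{-1}$ and $|z\overline{z'}-1|\ge|z-z'|$, it satisfies $|\na_zG|\le(\pi|z-z'|)^{-1}$.

\begin{lemma}\label{layer}
Let $\vp\in\mathcal C$, $\ell\ge d_0$ and $\delta_\ell=\sqrt\nu\max\{\ell^{-1},\ell^{1/2}\}$, with $C_*$ large. If $f$ is supported in $\{\ell\le d\le2\ell\}$ and $|f|\le e^{-c\psi^2/(\nu r)}$, then
\[
\|f\|_{L^1}\lesssim\ell\delta_\ell,\qquad\|\na\G f\|_{L^\infty}\lesssim\delta_\ell\log(2+\ell/\delta_\ell).
\]
\end{lemma}

\begin{proof}
Cover the support by $O(1)$ polar rectangles whose diameters are a small multiple of $\ell$. Since $\|\vp\|\le\min\{\ell,1\}/C_*$, on each rectangle one of $|\p_r\psi|$ and $|\psi_\theta|/r$ is $\gtrsim\min\{\ell,1\}$ throughout. Integrating first in that variable, we see that the integral of $|f|$ over any disc of radius $a$ is $O(a\min\{a,\delta_\ell\})$. Taking $a\asymp\ell$ gives the first bound. Summing over dyadic annuli centered at $z$ gives the second.
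\end{proof}

Let $\HH=\{(s,y):y>0\}$, and let $\HH_K$ be its intersection with the disc of radius $K$ about the origin.

\begin{lemma}\label{decomp}
Suppose $\Delta f=f_1+f_2$ in $\HH_{2K}$ and $f(s,0)=0$. Then $f=f'+f''$, where both terms vanish on $y=0$ and, in $\HH_K$,
\[
\|f'\|_{C^{2,1/2}}\lesssim_K\|f\|_{L^\infty}+\|f_1\|_{C^{1/2}}+\|f_2\|_{L^\infty},\qquad
|f''|+|\p_sf''|\lesssim_K\|f_2\|_{L^\infty}\,y\log(2+1/y).
\]
\end{lemma}

\begin{proof}
Let $f''$ be the Newtonian potential of the odd extension of $f_2$. Its gradient is log-Lipschitz, and $f''=\p_sf''=0$ on $y=0$. Apply the boundary Schauder estimate to $f'=f-f''$.
\end{proof}

The last lemma uses the sliding method \cite{BN}. The nonlinearity is not Lipschitz, so we need a quantitative form of the strong maximum principle of V\'azquez \cite{Va}.

\begin{lemma}\label{slide}
Let $f\in C(\R)\cap C^1(\R\setminus\{0\})$ satisfy $-C\le f'(x)\le C\log(2+1/|x|)$, and let $\sigma>0$. Suppose that $\eta\in C^2(\overline\HH)$ solves
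\[
\Delta\eta=f(\eta),\qquad\eta(s,0)=0,\qquad|\na(\eta-\sigma sy)|\le C .
\]
Then for every $K$ there is $c_K>0$ such that $\eta_s\ge c_Ky$ in $\HH_K$.
\end{lemma}

\begin{proof}
For $a>0$ let $w_a(s,y)=\eta(s+a,y)-\eta(s,y)$. Fix $y_0\ge2$ such that $\eta_s\ge1$, and hence $w_a\ge a$, for $y\ge y_0-1$. We first show that for some $c\in(0,1)$,
\begin{equation}\label{strong}
w_a\ge0\ \text{ in }\HH\quad\Longrightarrow\quad w_a\ge\min\{a,ay,c\}^2\ \text{ in }\HH .
\end{equation}
Let $m>0$ and $\mu=1+(C\log(2+1/m))^{1/2}$. The upper bound on $f'$ gives
\[
\Delta w_a\le Cw_a\log(2+1/w_a)\le(\mu-1)^2(w_a+m).
\]
Let $\ell$ denote the distance to $(s,y_0)$. In the annulus $\{1<\ell<y_0\}$, the function $a(e^{-\mu\ell}-e^{-\mu y_0})$ is a subsolution of $\Delta-(\mu-1)^2$, and it lies below $w_a+m$ on the boundary. Hence $w_a(s,y)\ge aye^{-\mu y_0}-m$ for $y\le y_0-1$. Take $m=\min\{a,ay,c\}^2$. If $c$ is small, then $e^{-\mu y_0}\ge2\sqrt m$, and \eqref{strong} follows.

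Next we show that $w_a\ge0$ for all $a>0$. This holds for large $a$, because $w_a\ge(\sigma a-2C)y$. Let $a_*$ be the infimum of those $a'>0$ such that $w_a\ge0$ for all $a\ge a'$, and suppose $a_*>0$. Fix a small $y_1>0$. By \eqref{strong} for $a_*$ and the boundedness of $\eta_s$ on $\{y\le y_0\}$, we have $w_a\ge0$ on $\{y\ge y_1\}$ for $a$ near $a_*$. In the strip $\{0<y<y_1\}$, the negative part $w_a^-$ is bounded, vanishes on both sides, and satisfies $-\Delta w_a^-\le Cw_a^-$ since $f'\ge-C$. So $\sup w_a^-\le Cy_1^2\sup w_a^-$. Thus $w_a^-=0$, contradicting the choice of $a_*$.

It follows that $\eta_s\ge0$ and that $\eta$ is strictly increasing in $s$. By \eqref{strong}, for small $\ve$ and $y\ge\ve$, the set $\{s:|\eta(s,y)|<\ve^4/2\}$ has length at most $\ve$. Hence $V=C\log(2+1/|\eta|)$ belongs to $L^4(\HH_K)$ for every $K$, and $\Delta\eta_s=f'(\eta)\eta_s\le V\eta_s$.

Hopf's lemma holds for this inequality. Indeed, take an annulus in $\HH$ with radii $\ell/2$ and $\ell$ such that $\eta_s\ge c'>0$ on the inner circle. Let $h_0$ be harmonic in it, equal to $1$ on the inner circle and $0$ on the outer one. Let $-\Delta h_1=V$ with zero boundary values. Then $|\na h_1|\lesssim\ell^{1/2}\|V\|_{L^4}$, so $0\le h_1\le h_0/2$ if $\ell$ is small. Since $\Delta(h_0-h_1)\ge V(h_0-h_1)$, comparison gives $\eta_s\ge c'h_0/2$. As $\eta_s\not\equiv0$, the usual argument now yields $\eta_s>0$ in $\HH$ and $\eta_{sy}>0$ on $y=0$. The lemma follows because $\eta_s\in C^1(\overline\HH)$.
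\end{proof}

\end{document}
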